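# Eulerian Walkers in the Steady State: Diffusivity via the UST Peano Curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Eulerian walker (rotor walk) on $\mathbb Z^2$ in its steady state, where the rotors form a uniform spanning tree (UST) oriented towards the walker. We prove that the walk is diffusive, as predicted in the physics literature. Its displacement at time $t$ is of order $\sqrt t$ in probability, and its mean square displacement is linear in $t$ up to a logarithmic factor. The proof rests on an exact identity in law between regions filled by the walker and regions filled by the UST Peano curve.

## 1 Introduction

In [PDDK96], Priezzhev, Dhar, Dhar and Krishnamurthy introduced the Eulerian walker as a model of self-organized criticality. Each vertex of $\mathbb Z^2$ carries a *rotor*, that is, an outgoing directed edge. At each step, the walker turns the rotor at its position counterclockwise by a right angle and then follows it. All the randomness lies in the initial rotors.

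Two regimes were predicted. For independent uniform rotors, the walker should explore a region of radius $t^{1/3}$ in time $t$. The corresponding lower bound on the range is proved in [FLP16], and a proof of the full prediction has been announced in [BP26]. Once the rotors have reached their steady state, the walker should instead diffuse, with mean square displacement of order $t$; see [PDDK96, PPS98]. This article concerns the second regime.

On a finite graph, the walk eventually repeats an Euler tour. In the steady state, the rotors away from the walker form a uniform spanning tree oriented towards the walker [HLM+08]. The infinite-volume version is the following. Take the UST $U$ of $\mathbb Z^2$, orient it towards the origin $o$, choose the rotor at $o$ uniformly and independently, and start the walker at $o$.

Chan, Greco, Levine and Li [CGLL21] showed that this environment is stationary as seen from the walker. They also proved an invariance principle for a class of walks which update their rotors at random. That theorem does not cover the deterministic rule. For the Eulerian walker, we are not aware of any earlier upper bound on the displacement with the predicted exponent.

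### 1.1 Diffusivity

Denote by $(X_t)$ the Eulerian walker in the steady state on $\mathbb Z^2$, and by $\|\cdot\|$ the supremum norm. Our first result gives the order of the displacement up to constants.

**Theorem 1.1.** *There exist $c,C>0$ such that, for all integers $t\ge1$,*
$$
\mathbb P\Big[\max_{0\le s\le t}\|X_s\|\ge\lambda\sqrt t\Big]\le C\lambda^{-c}\quad(\lambda\ge1),\qquad
\mathbb P\big[\|X_t\|\le \sqrt t/\lambda\big]\le C\lambda^{-c}\quad(1\le\lambda\le\sqrt t).
$$

These tails are too heavy to control the second moment, which requires a separate argument.

**Theorem 1.2.** *There exist $c,C>0$ such that, for all large $t$,*
$$
ct\le \mathbb E\|X_t\|^2\le \mathbb E\max_{0\le s\le t}\|X_s\|^2\le t(\log t)^C .
$$
*Moreover, almost surely, $\sqrt t/5\le\max_{0\le s\le t}\|X_s\|\le\sqrt t(\log t)^C$ for all large $t$.*

We expect that the logarithm in the second moment can be removed, but we do not prove this. We also do not treat the steady state with absorbing boundary, where the tree is oriented away from the walker and towards the boundary.

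Although the scaling is diffusive, there is no invariance principle.

**Corollary 1.3.** *There is no sequence $n_j\to\infty$ and no covariance matrix $\Sigma$ such that $X_{\lfloor n_js\rfloor}/\sqrt{n_j}$ converges in law to $N(0,s\Sigma)$ for every $s\in[0,1]$.*

### 1.2 Comparison with the Peano curve

The dynamics is invertible, so we may run the walk for all times $t\in\mathbb Z$. For a face $f$, consider the four directed edges having $f$ on their right. Let $I_f$ be the time interval from the first to the last traversal of one of them. Let $D_f$ be the set of faces lying on the right of the edges traversed during $I_f$.

Let $f_0$ be the face on the right of the step taken at time $0$. For $r>0$, denote by $B_r$ the largest set $D_f$ which contains $f_0$ and has diameter less than $r$. If there is no such set, put $B_r=\emptyset$.

The same definitions apply to the Peano curve running between $U$ and its dual tree, whose scaling limit is $\mathrm{SLE}_8$ [LSW04]. For that curve, $D_f$ is the set of descendants of $f$ in the dual tree. We denote the corresponding largest set by $B_r^*$.

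**Theorem 1.4.** *Almost surely, the two-sided walk traverses every directed edge exactly once, and any two intervals $I_f$ are nested or disjoint. For every $r>0$, conditionally on the step taken at time $0$, the sets $B_r$ and $B_r^*$ have the same law.*

Our interest in UST Peano curves comes from their study by Han, Liu and Wu [HLW20]. There, an observable due to Smirnov is analyzed through a bijection which deletes one edge from a branch of the tree. This turns a question about the two sides of the Peano curve into an exact count.

We do not need the observable itself, but our count also involves an edge deletion. A step of the Eulerian walker closes a cycle and deletes one of its edges, and this leaves the enclosed region unchanged. Hence one count computes the laws of both $B_r$ and $B_r^*$. For Theorem 1.2 we also compare the trunk and the dual trunk, notions which go back to Schramm [Sch00].

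Lemma 3.2 below is a form of the known fact that the walker reverses a cycle while filling its interior [PPS98, HLM+08]. Related algebraic links between rotor-routing and the contour of a planar tree appear in [CCG15, BW18]. The new steps are the identity in law and the displacement bounds. Theorem 1.4 concerns one scale at a time, and we do not claim that the walk converges to $\mathrm{SLE}_8$.

In Section 2, we collect facts about the UST. In Section 3, we prove Theorems 1.4 and 1.1. In Section 4, we prove Theorem 1.2 and Corollary 1.3.

## 2 Preliminaries on UST

**Notations.** We identify faces with their centers. We write $Q(x,a)=\{y:\|y-x\|\le a\}$, and we measure diameters in $\|\cdot\|$. Constants $c,C>0$ are universal and may change from line to line.

For a directed edge $d$, denote by $[d]$ the underlying edge, by $\bar d$ its reversal, and by $\sigma d$ its counterclockwise rotation by a right angle about its tail. Let $f^R(d)$ and $f^L(d)$ be the faces on its right and on its left. Then $f^R(\sigma d)=f^L(d)$. The four directed edges with a given right face run clockwise around it, and the successor of $d$ among them is $\sigma\bar d$.

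**Trees and duality.** By a *tree* we mean a one-ended spanning tree $T$ of $\mathbb Z^2$. Its dual $T^*$ is a one-ended spanning tree of the dual lattice. Almost surely $U$ is such a tree, and $U^*$ is a UST of the dual lattice [BLPS01].

In both $T$ and $T^*$, the *parent* of a vertex is the next vertex on its path to infinity. For a face $f$, let $D_T(f)$ be the finite set of its descendants in $T^*$, including $f$. Let $e_T(f)$ be the edge separating $f$ from its parent. Planar duality gives the following.

- The set $D_T(f)$ is the interior of the cycle formed by $e_T(f)$ and the path of $T$ joining its endpoints.
- Conversely, suppose that a simple cycle has exactly one edge $e$ outside $T$. Then its interior is $D_T(f)$, where $f$ is the inner face at $e$, and $e=e_T(f)$.

**Distance and volume estimates.** Let $B_U(x,k)$ be the ball of radius $k$ for the graph distance of $U$. We use the following estimates of Barlow and Masson [BM11, Theorems 1.1 and 1.2], combined with the sharp growth rate $5/4$ of loop-erased random walk [Law14]. For $a,k,\lambda\ge1$,
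$$
\mathbb P\big[B_U(x,\lambda^{-1}a^{5/4})\not\subset Q(x,a)\big]\le Ce^{-c\lambda^{c}},\tag{2.1}
$$
$$
\mathbb P\big[Q(x,a)\cap\mathbb Z^2\not\subset B_U(x,\lambda a^{5/4})\big]\le C\lambda^{-c},\tag{2.2}
$$
$$
\mathbb P\big[|B_U(x,k)|\le\lambda^{-1}k^{8/5}\big]\le Ce^{-c\lambda^{c}}.\tag{2.3}
$$
They hold for $U^*$ as well.

**Lemma 2.1.** *For $1\le\rho\le r$, with probability at least $1-C(\rho/r)^c$ there is a face $g$ such that $D_U(g)$ contains every face in $Q(o,\rho)$ and has diameter less than $r$.*

*Proof.* For $1\le a\le b$, apply (2.1) and (2.2) to the ball $B_U(x,(ab)^{5/8})$. This ball is connected in $U$, so
$$
\mathbb P[\text{some path of $U$ between two vertices of $Q(x,a)$ leaves $Q(x,b)$}]\le C(a/b)^c.\tag{2.4}
$$

We may assume that $r/\rho$ is large. Set $R=\sqrt{\rho r}$ and fix a face $f$ at the origin. By (2.4) for $U^*$, with probability at least $1-C(\rho/r)^c$ the subtree of $U^*$ spanned by the faces in $Q(o,\rho)$ lies in $Q(f,R)$. Let $g$ be the face of this subtree which is an ancestor of all the others. Then $D_U(g)$ contains every face in $Q(o,\rho)$, and the endpoints of $e_U(g)$ lie in $Q(o,R+1)$.

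By (2.4) for $U$, outside another event of probability $C(\rho/r)^c$, the path of $U$ joining these endpoints stays in $Q(o,r/3)$. Together with $e_U(g)$, this path bounds $D_U(g)$. ∎

## 3 Blocks of the Eulerian walk

### 3.1 The dynamics on trees

A *state* is a pair $(T,d)$ of a tree and a directed edge. The walker is at the tail $v$ of $d$ and is about to traverse $d$. The rotor at $v$ is $\sigma^{-1}d$, and every other rotor points along $T$ towards $v$.

Let $w$ be the head of $d$, and let $d'$ be the first directed edge of the path of $T$ from $w$ to $v$. One step of the walk is the map
$$
\Phi(T,d)=\begin{cases}(T,\ \sigma\bar d),&[d]\in T,\\[2pt] \big(T\cup\{[d]\}\setminus\{[d']\},\ \sigma d'\big),&[d]\notin T.\end{cases}\tag{3.1}
$$
We write $(T_t,d_t)=\Phi^t(T_0,d_0)$, so that $X_t$ is the tail of $d_t$. In the steady state, $T_0=U$ and $d_0$ is uniform among the directed edges leaving $o$.

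Let $\mathfrak m$ be the product of the law of $U$ and the counting measure on directed edges. The next lemma is known [HLM+08, CGLL21]. We include its proof because it contains the edge deletion used throughout.

**Lemma 3.1.** *The map $\Phi$ is a bijection preserving $\mathfrak m$. In the steady state, the sequence $(T_t-X_t,\ d_t-X_t)_{t\in\mathbb Z}$ is stationary.*

*Proof.* For a fixed $d$, the map $\Phi$ sends $\{(T,d):[d]\in T\}$ onto $\{(T,\sigma\bar d):[d]\in T\}$ without changing the tree.

Next, let $\mathcal C$ be an oriented simple cycle with consecutive directed edges $d,d'$. Then $\Phi$ sends
$$
\{(T,d):\mathcal C\setminus\{[d]\}\subset T\}\quad\text{onto}\quad\{(T',\sigma d'):\mathcal C\setminus\{[d']\}\subset T'\}
$$
by exchanging two edges. In any finite box containing $\mathcal C$, this exchange is a bijection between the two sets of spanning trees. It therefore preserves the uniform measure. Both sets are cylinder sets, so this passes to the infinite-volume limit.

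The source sets partition the state space, and so do their images. This proves the first claim. The second follows because $\Phi$ commutes with translations and $\mathfrak m$ is translation invariant. ∎

### 3.2 Blocks

**Lemma 3.2.** *Fix a tree $T$ and a face $f$. Let $a_1,a_2,a_3,a_4$ be the directed edges with right face $f$, in clockwise order, with $[a_4]=e_T(f)$. The orbit of $(T,a_1)$ passes through $(T,a_2)$, $(T,a_3)$, $(T,a_4)$ in this order. From $a_1$ to $a_4$ inclusive, it traverses each directed edge with right face in $D_T(f)$ exactly once, and no other directed edge.*

*Proof.* We use induction on $|D_T(f)|$. Fix $i\le3$ and start from $(T,a_i)$. If $[a_i]\in T$, then $\Phi(T,a_i)=(T,a_{i+1})$.

Otherwise, $f^L(a_i)$ is a child of $f$ in $T^*$. Let $D'=D_T(f^L(a_i))$. Its boundary $\mathcal C$, oriented counterclockwise, passes through $a_i$. Let $d'$ be the next directed edge of $\mathcal C$. By (3.1),
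$$
\Phi(T,a_i)=(T',\sigma d'),\qquad T'=T\cup\{[a_i]\}\setminus\{[d']\}.
$$

The only edge of $\mathcal C$ outside $T'$ is $[d']$. Hence $D'=D_{T'}(f')$ for $f'=f^L(d')$, and $e_{T'}(f')=[d']$. The first and fourth directed edges of $f'$, in the order of the statement, are $\sigma d'$ and $\bar d'$. By induction, the orbit traverses exactly the directed edges with right face in $D'$, ending with the state $(T',\bar d')$.

The path of $T'$ from the head of $\bar d'$ to its tail follows $\mathcal C$ clockwise and begins with $\bar a_i$. Thus
$$
\Phi(T',\bar d')=(T,\sigma\bar a_i)=(T,a_{i+1}).
$$
Since $D_T(f)$ is the disjoint union of $\{f\}$ and the descendant sets of its children, the claim follows. ∎

We call the time interval described in Lemma 3.2 a *block*, and we call $D_T(f)$ its *region*. A block with region $D$ consists of $4|D|$ times.

As $\Phi$ is invertible, each time $s$ determines a block $I(s)\ni s$, by applying the lemma to $T_s$ and $f^R(d_s)$. The proof shows that a block consists of four times belonging to $f$ and of at most three smaller blocks between them. We call these its *children*.

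**Lemma 3.3.** *Let $I=[a,b]$ be a block with region $D$, and let $(T,d)$ be the state at time $a-1$. Then $d$ is a counterclockwise directed edge of $\partial D$, we have $\partial D\setminus\{[d]\}\subset T$, and $I$ is a child of $I(a-1)$.*

*Moreover, the blocks containing a given time form an increasing chain with union $\mathbb Z$, and no directed edge is traversed twice.*

*Proof.* Let $(T',a_1)$ be the state at time $a$, with the notation of Lemma 3.2. Then $d'=\bar a_4$ is a counterclockwise directed edge of $\partial D$, and $a_1=\sigma d'$.

Let $d$ precede $d'$ on $\partial D$, and set $T=T'\cup\{[d']\}\setminus\{[d]\}$. By (3.1), $\Phi(T,d)=(T',a_1)$, so $(T,d)$ is the state at time $a-1$. In $T^*$, the set $D$ is the descendant set of a child of $f^R(d)$. By the proof of Lemma 3.2, $I$ is a child of $I(a-1)$.

Thus every block has a parent, which extends it strictly on both sides. By induction on the size, every block containing $s$ is $I(s)$ or an iterated parent of $I(s)$. These blocks form a chain with union $\mathbb Z$. In particular, any two times lie in a common block, and within a block the traversed directed edges are distinct. ∎

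It follows that the blocks are exactly the intervals $I_f$ of Section 1.2, and that their regions are the sets $D_f$. Any two blocks are nested or disjoint. We call a block *$r$-small* if its region has diameter less than $r$. Then $B_r$ is the region of the largest $r$-small block containing time $0$.

### 3.3 Proof of Theorem 1.4

Fix $d_0$. Let $D$ be the interior of a simple cycle, with $f^R(d_0)\in D$ and $\operatorname{diam}D<r$. Let $E_D$ be the set of states $(T,d)$ satisfying the following three conditions:

- $d$ is a counterclockwise directed edge of $\partial D$;
- $\partial D\setminus\{[d]\}\subset T$;
- $\operatorname{diam}D_T(f^R(d))\ge r$.

We will show that
$$
\mathbb P[B_r^*=D\mid d_0]=\mathfrak m(E_D)=\mathbb P[B_r=D\mid d_0].\tag{3.2}
$$

First, $B_r^*=D$ means that $D$ is the descendant set of a face whose parent has a descendant set of diameter at least $r$. Equivalently, $(U,d)\in E_D$ for some $d$. Such a $d$ is unique, since $[d]$ is the only edge of $\partial D$ outside $U$. This gives the first equality.

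Second, take $(T,d)\in E_D$. By the proof of Lemma 3.2, the next $4|D|$ states form a block with region $D$. Its parent has region $D_T(f^R(d))$, so the parent is not $r$-small. Exactly one of these states, say $\Phi^k(T,d)$, has directed edge $d_0$. The walk started from that state has $B_r=D$.

Conversely, by Lemma 3.3, every state with directed edge $d_0$ and with $B_r=D$ arises in this way from exactly one element of $E_D$, namely the state preceding its block with region $D$. Partition $E_D$ according to the value of $k$. Each $\Phi^k$ preserves $\mathfrak m$, and the images are disjoint. This gives the second equality in (3.2). The probabilities of the empty set then agree as well.

Combining (3.2) with Lemma 2.1, we obtain
$$
\mathbb P[B_r\text{ contains every face in }Q(o,\rho)]\ge1-C(\rho/r)^c,\qquad1\le\rho\le r.\tag{3.3}
$$
Letting $r\to\infty$ and then $\rho\to\infty$ shows that, almost surely, every directed edge is traversed. The remaining assertions are contained in Lemma 3.3. ∎

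### 3.4 Proof of Theorem 1.1

We may assume that $\lambda$ is large. Let $I$ be the largest $r$-small block containing $0$, when it exists.

*Upper bound.* Take $r=\lambda\sqrt t/2$ and $\rho=\sqrt{\lambda t}$. By (3.3), outside an event of probability $C\lambda^{-c}$, we have $|B_r|\ge\rho^2$, and so $|I|\ge4\lambda t$.

Consider the maximal $r$-small blocks having at least $4\lambda t$ elements. They are disjoint intervals, and by Lemma 3.1 their right endpoints form a stationary subset of $\mathbb Z$. A given time is therefore such an endpoint with probability at most $1/(4\lambda t)$. Consequently,
$$
\mathbb P\big[|I|\ge4\lambda t,\ [0,t]\not\subset I\big]\le\frac1{4\lambda}.
$$
If $[0,t]\subset I$, then all of $X_0,\dots,X_t$ are vertices of faces of $B_r$. Hence $\|X_s\|<r+1\le\lambda\sqrt t$ for $0\le s\le t$.

*Lower bound.* Take $r=\sqrt t/4$ and $\rho=\sqrt t/\lambda+1\le2\sqrt t/\lambda$. Since $t\ge\lambda^2$ is large, we have $|I|\le4(r+1)^2\le t$. Therefore $t\notin I$.

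By (3.3), outside an event of probability $C\lambda^{-c}$, every directed edge with tail in $Q(o,\sqrt t/\lambda)$ is traversed during $I$. By Lemma 3.3, $d_t$ is not one of these edges. Thus $\|X_t\|>\sqrt t/\lambda$. ∎

## 4 Mean square displacement

The goal of this section is the following tail estimate.

**Proposition 4.1.** *For all integers $t\ge1$ and $r\ge2$,*
$$
\mathbb P\Big[\max_{0\le s\le t}\|X_s\|\ge10r\Big]\le C(\log r)^C\,\frac t{r^2}.
$$

Call a time $s$ *$r$-exposed* if there is no $r$-small block whose region contains both $f^R(d_s)$ and $f^L(d_s)$. The proof has two parts. In Section 4.1, we use Theorem 1.4 to show that exposed times have density at most about $r^{-3/4}$. In Section 4.2, we show that travelling a distance $10r$ requires about $r^{5/4}$ exposed times.

We fix the following notation.

- We may assume that $r$ is large. We write $a\lesssim b$ for $a\le C(\log r)^Cb$.
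- Set $\Lambda=(\log r)^A$, where $A$ is a large constant. A tree or dual tree $V$ is *regular around $x$* if, for all its vertices $y\in Q(x,r^3)$ and all integers $1\le k\le r^3$,
$$
B_V(y,k)\subset Q(y,\Lambda k^{4/5}),\qquad|B_V(y,k)|\ge k^{8/5}/\Lambda.\tag{4.1}
$$
By (2.1), (2.3) and a union bound, we can choose $A$ so that $U$ and $U^*$ are regular around a given point with probability at least $1-Cr^{-10}$.
- The *$\ell$-trunk* of $V$ is the set of its vertices whose descendant set has diameter at least $\ell$. It contains the ancestors of each of its elements.

### 4.1 The density of exposed times

**Lemma 4.2.** *Suppose that $V$ is regular around $o$. For $1\le\ell\le r$ and $z\in Q(o,10r)$, the $\ell$-trunk of $V$ has $\lesssim\ell^{5/4}$ vertices in $Q(z,10\ell)$.*

*Proof.* Set $k=\lfloor(\ell/4\Lambda)^{5/4}\rfloor$. If $k=0$, then $\ell\lesssim1$ and the claim is trivial. Suppose that $k\ge1$.

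A vertex $y\in Q(z,10\ell)$ of the $\ell$-trunk has a descendant at distance at least $\ell/2$. By (4.1), it therefore has a descendant $\hat y$ exactly $k+1$ generations below it. The ball $B_V(\hat y,k)$ consists of descendants of $y$ lying between $1$ and $2k+1$ generations below $y$. By (4.1), this ball is contained in $Q(y,\ell)$ and has at least $k^{8/5}/\Lambda\gtrsim\ell^2$ vertices.

Give each vertex of $V$ an integer level, one more than the level of its parent. If two distinct such vertices $y$ have levels congruent modulo $2k+1$, then their balls are disjoint. Indeed, equal levels give disjoint descendant sets, and different levels give disjoint ranges of levels.

All the balls lie in $Q(z,11\ell)$. Each residue class thus contains $\lesssim1$ of the vertices $y$, and there are $2k+1\lesssim\ell^{5/4}$ classes. ∎

**Lemma 4.3.** *For every $s$, we have $\mathbb P[s\text{ is $r$-exposed}]\lesssim r^{-3/4}$.*

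*Proof.* By stationarity and Theorem 1.4, this probability equals $\mathbb P[f^L(d_0)\notin B_r^*]$.

For an edge $e$, let $m(e)$ be the first common ancestor in $U^*$ of the two faces at $e$. Call $e$ *bad* if $m(e)$ belongs to the $r$-trunk of $U^*$. If $f^L(d_0)\notin B^*_r$, then $[d_0]$ is bad. By translation invariance, it suffices to prove the following: when $U$ and $U^*$ are regular around $o$, there are $\lesssim r^{5/4}$ bad edges with an endpoint in $Q(o,r)$.

Lemma 4.2 shows that the $r$-trunk of $U^*$ has $\lesssim r^{5/4}$ faces in $Q(o,6r)$. If $e\notin U$, then $e$ is a side of $m(e)$. There are therefore $\lesssim r^{5/4}$ bad edges of this kind.

Suppose that $e\in U$ joins a vertex $y$ to its parent. Let $\delta$ be the diameter of the descendant set of $y$ in $U$. The path of $U^*$ between the two faces at $e$ runs around this set, and each face of the path has a vertex in the set. Hence
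$$
\|m(e)-y\|\le\delta+1.
$$
The edges with $\delta=0$ are again counted by the $r$-trunk of $U^*$. The edges with $\delta\ge r$ are counted by the $r$-trunk of $U$. Each of these cases contributes $\lesssim r^{5/4}$.

It remains to treat $\ell\le\delta<2\ell$, where $\ell\le r$ is a power of two. Choose a maximal set $M$ of faces of the $r$-trunk of $U^*$ in $Q(o,5r)$ at mutual distances greater than $\ell$. Let $k=\lfloor(\ell/4\Lambda)^{5/4}\rfloor$.

By (4.1), each $m\in M$ and its first $k$ ancestors lie in $Q(m,\ell/4)$. These sets of $k+1$ faces are disjoint, and they belong to the $r$-trunk. Therefore
$$
|M|\lesssim\frac{r^{5/4}}{k+1}\lesssim(r/\ell)^{5/4}.
$$

The vertex $y$ belongs to the $\ell$-trunk of $U$, and it lies within distance $4\ell$ of a face of $M$. By Lemma 4.2, the number of such vertices is $\lesssim|M|\,\ell^{5/4}\lesssim r^{5/4}$. Summing over the $O(\log r)$ values of $\ell$ completes the proof. ∎

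### 4.2 The last-exit path

**Lemma 4.4.** *Let $u\ge1$ with $X_u\ne X_0$, and let $\gamma$ be the directed path of $T_u$ from $X_0$ to $X_u$. Every directed edge of $\gamma$ whose tail is at distance more than $2r$ from both $X_0$ and $X_u$ is traversed at an $r$-exposed time in $[0,u)$.*

*Proof.* At time $u$, the rotor at a vertex other than $X_u$ which was visited during $[0,u)$ is its last exit edge. This edge leads to a vertex visited later. Starting from $X_0$ and following the rotors, we see that each directed edge of $\gamma$ is the last exit from its tail before time $u$.

Let $d$ be a directed edge as in the statement. Suppose that both of its faces belong to the region $D$ of an $r$-small block $I$. Then $d$ is traversed during $I$. Neither $X_0$ nor $X_u$ is a vertex of a face of $D$, so $I\subset(0,u)$.

Let $\tilde d$ be the first directed edge of $\gamma$ with both faces in $D$, and let $y$ be its tail. The preceding edge of $\gamma$ has a face outside $D$, so $y$ lies on the simple cycle $\partial D$.

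By Lemma 3.2, the exits from $y$ during $I$ are exactly the directed edges leaving $y$ with right face in $D$. These form a proper interval in the counterclockwise order at $y$, and the rotor uses them in that order. The last of them has its left face outside $D$. Hence $\tilde d$ is not the last exit from $y$ during $I$, and so it is not the last exit before time $u$. This is a contradiction. ∎

*Proof of Proposition 4.1.* We may assume that $t\le r^2$. By Lemma 3.1, outside an event of probability $Ctr^{-10}$, the tree $T_u$ is regular around $X_u$ for every $1\le u\le t$.

Suppose that this holds and that $\|X_u\|\ge10r$ for some $u\le t$. The path $\gamma$ of Lemma 4.4 has a subpath crossing the annulus $\{3r\le\|x\|\le4r\}$ and contained in it. This subpath lies in $Q(X_u,r^3)$, and its endpoints are at distance at least $r$. By (4.1), it has at least $(r/\Lambda)^{5/4}$ edges.

All its vertices are at distance more than $2r$ from $X_0$ and $X_u$. By Lemma 4.4, the interval $[0,t)$ therefore contains at least $(r/\Lambda)^{5/4}$ times which are $r$-exposed. Markov's inequality and Lemma 4.3 give
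$$
\mathbb P\Big[\max_{0\le s\le t}\|X_s\|\ge10r\Big]\lesssim tr^{-10}+\frac{t\,r^{-3/4}}{r^{5/4}}\lesssim\frac t{r^2}.\qquad∎
$$

### 4.3 Consequences

*Proof of Theorem 1.2.* The lower bound on $\mathbb E\|X_t\|^2$ follows from the second estimate of Theorem 1.1, with $\lambda$ a large constant.

Write $M_t=\max_{0\le s\le t}\|X_s\|$. Since $M_t\le t$, Proposition 4.1 gives
$$
\mathbb EM_t^2\le C+C\sum_{r=2}^{t}r\,\mathbb P[M_t\ge10r]\le C+Ct\sum_{r=2}^t\frac{(\log r)^C}r,
$$
which is at most $t(\log t)^{C}$ for large $t$, after increasing $C$.

For the almost sure upper bound, apply Proposition 4.1 with $t=2^j$ and $r=\lceil2^{j/2}j^{C'}\rceil$, where $C'$ is large. The resulting probabilities are summable. The claim follows from the Borel–Cantelli lemma and the monotonicity of $M_t$.

Finally, the first $t$ steps use distinct directed edges. Hence $4(2M_t+1)^2\ge t$, which gives the almost sure lower bound. ∎

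*Proof of Corollary 1.3.* Each vertex is visited at most four times. Thus, for $\epsilon>0$,
$$
\frac1n\sum_{k=0}^{n-1}\mathbb P\big[\|X_k\|<\epsilon\sqrt n\big]\le\frac{4(2\epsilon\sqrt n+1)^2}n.
$$
Suppose that the convergence holds, and let $Z_s$ have law $N(0,s\Sigma)$. The portmanteau theorem and Fatou's lemma give
$$
\int_0^1\mathbb P[\|Z_s\|<\epsilon]\,ds\le16\epsilon^2.
$$
On the other hand, $\mathbb P[\|Z_s\|<\epsilon]\ge c_\Sigma\,\epsilon^2/s$ for $s\ge\epsilon^2$, with $c_\Sigma>0$. The integral is therefore at least $2c_\Sigma\,\epsilon^2\log(1/\epsilon)$. This is a contradiction for small $\epsilon$. ∎

## References

[BLPS01] I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. *Ann. Probab.*, 29:1–65, 2001.

[BM11] M. T. Barlow and R. Masson. Spectral dimension and random walks on the two dimensional uniform spanning tree. *Comm. Math. Phys.*, 305:23–57, 2011.

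[BP26] A. Bou-Rabee and Y. Peres. Eulerian walkers on $\mathbb Z^2$ have range exponent $2/3$. Preprint, 2026.

[BW18] M. Baker and Y. Wang. The Bernardi process and torsor structures on spanning trees. *Int. Math. Res. Not.*, 2018(16):5120–5147.

[CCG15] M. Chan, T. Church and J. A. Grochow. Rotor-routing and spanning trees on planar graphs. *Int. Math. Res. Not.*, 2015(11):3225–3244.

[CGLL21] S. H. Chan, L. Greco, L. Levine and P. Li. Random walks with local memory. *J. Stat. Phys.*, 184, 2021.

[FLP16] L. Florescu, L. Levine and Y. Peres. The range of a rotor walk. *Amer. Math. Monthly*, 123:627–642, 2016.

[HLM+08] A. E. Holroyd, L. Levine, K. Mészáros, Y. Peres, J. Propp and D. B. Wilson. Chip-firing and rotor-routing on directed graphs. In *In and Out of Equilibrium 2*, Progr. Probab. 60, 331–364. Birkhäuser, 2008.

[HLW20] Y. Han, M. Liu and H. Wu. Hypergeometric SLE with $\kappa=8$: convergence of UST and LERW in topological rectangles. arXiv:2008.00403, 2020.

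[Law14] G. F. Lawler. The probability that planar loop-erased random walk uses a given edge. *Electron. Commun. Probab.*, 19, no. 51, 2014.

[LSW04] G. F. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. *Ann. Probab.*, 32:939–995, 2004.

[PDDK96] V. B. Priezzhev, D. Dhar, A. Dhar and S. Krishnamurthy. Eulerian walkers as a model of self-organized criticality. *Phys. Rev. Lett.*, 77:5079–5082, 1996.

[PPS98] A. M. Povolotsky, V. B. Priezzhev and R. R. Shcherbakov. Dynamics of Eulerian walkers. *Phys. Rev. E*, 58:5449–5454, 1998.

[Sch00] O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. *Israel J. Math.*, 118:221–288, 2000.
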